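\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\Fq}{\FF_q}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\mot}{\mathsf{M}}
\newcommand{\oK}{\overline{K}}
\newcommand{\tpi}{\widetilde{\pi}}
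\newcommand{\ls}[1]{(\!(#1)\!)}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rad}{rad}

\title[Digits of periods of Anderson $t$-motives]{Digits of periods of Anderson $t$-motives and normality of the reciprocal of the Carlitz period}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the digits of periods of Anderson $t$-motives in a polynomial base. We prove that the reciprocal of the Carlitz period, divided by its usual algebraic factor, is normal in almost every prime base when $q$ is large, and in the base $\theta^3+\theta+1$ when $q=2$. For every $t$-motive of dimension prime to the characteristic whose Galois group acts absolutely irreducibly, we prove that each irrational period in $\Fq\ls{1/\theta}$ contains every finite word of digits in almost every prime base. In the opposite direction, every such period has a base in which almost all of its digits vanish. The proofs use Cartier operators on $t$-motives, rigidity of semigroup actions on tori, and a Diophantine estimate obtained from hyperderivatives.
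\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $q$ be a power of a prime $p$, and put $A=\Fq[\theta]$, $K=\Fq(\theta)$ and $K_\infty=\Fq\ls{1/\theta}$. By Papanikolas' theorem \cite{Pap}, the algebraic relations among the periods of a $t$-motive are governed by its Galois group. Chang and Papanikolas \cite{CP} computed this group for Drinfeld modules. Maurischat and Namoijam \cite{MN} recently showed that, when a Galois image is open, hyperdifferentiating the periods produces no unexpected relation.

Hyperderivatives encode the digits of a Laurent series along arithmetic progressions. These theorems therefore exclude certain patterns in the digits of a period, and one is led to ask whether the digits avoid any pattern at all. For real constants such as $\pi$, this is Borel's normality problem, and it is wide open.

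Let $b\in A$ be non-constant. The fractional part of $x\in K_\infty$ has a unique expansion $\sum_{n\geq1}x_nb^{-n}$ with digits $x_n\in A$ of degree less than $\deg b$. We call $x$ \emph{disjunctive} in base $b$ if every finite word of digits occurs, and \emph{normal} if every word of length $\ell$ occurs with frequency $|b|^{-\ell}$. Equivalently, the sequence $(b^nx)$ is dense, respectively equidistributed, in $\TT=K_\infty/A$. Already the first property implies that $1$ and all the hyperderivatives of $x$ are linearly independent over $K$, since a linear relation confines $(b^nx)$ to a nowhere dense set.

The basic example is the one-unit part of the reciprocal of the Carlitz period $\tpi$,
\[
\varpi:=\prod_{i\geq1}\bigl(1-\theta^{1-q^i}\bigr)=\frac{(-\theta)^{q/(q-1)}}{\tpi}.
\]
Allouche \cite{All} used its digits in base $\theta$ to reprove the transcendence of $\tpi$. Firicel \cite{Fir} showed that these digits contain only $O(\ell^2)$ words of length $\ell$, and only $O(\ell)$ if $q\geq3$. So $\varpi$ is very far from normal in base $\theta$. We are not aware of a published proof that any classical period is normal, or even disjunctive, in any base. We show that the behaviour in base $\theta$ is exceptional.

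\subsection{The Carlitz period}
A \emph{prime} is a monic irreducible element of $A$. We say that a property holds for \emph{almost every prime} if the proportion of primes of degree $d$ having it tends to $1$ as $d\to\infty$ through a set of integers of natural density one.

\begin{maintheorem}[see Theorems \ref{T:normal} and \ref{T:explicit}]\label{A}\
\begin{enumerate}[(i)]
\item There is an absolute constant $q_0$ such that, for all $q\geq q_0$, the series $\varpi$ is normal in base $b$ for almost every prime $b$.
\item For $q=2$, the series $1/\tpi$ is normal in base $\theta^3+\theta+1$.
\end{enumerate}
\end{maintheorem}

\subsection{Periods of general $t$-motives}
Let $\mot$ be an effective $t$-motive over $K$ with rigid analytic trivialization $\Upsilon$. We take periods from the matrix $\Upsilon^{(1)}|_{t=\theta}$ of Papanikolas' theorem, so that the Carlitz motive has period $1/\tpi$ (see Definition \ref{D:period}). For disjunctivity we need no condition on $q$, and we can treat motives of any rank.

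\begin{maintheorem}[see Theorem \ref{T:dense}]\label{B}
Suppose that the motivic Galois group of $\mot$ over $\oK$ acts absolutely irreducibly and that the dimension of $\mot$ is prime to $p$. Then every period $x\in K_\infty\setminus K$ of $\mot$ is disjunctive in base $b$ for almost every prime $b$.
\end{maintheorem}

This applies to $\varpi^n$ for $p\nmid n$, and hence to the reciprocal Carlitz zeta values $1/\zeta(n)$ with $(q-1)\mid n$ and $p\nmid n$. It also applies to $\omega/\tpi$, where $\omega\in\tpi K_\infty$ is a non-zero period of a Drinfeld module of rank $2$ over $K$ without complex multiplication (Example \ref{E:Drinfeld}).

The classical real constants are expected to be normal in every base. The analogous statement fails for every $t$-motive.

\begin{maintheorem}[see Theorem \ref{T:sparse}]\label{C}
Let $x\in K_\infty$ be a period of any effective $t$-motive over $K$. Then there is a base in which the non-zero digits of $x$ have density zero.
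\end{maintheorem}

\begin{Remark}
Effectivity is essential to the method. We obtain nothing about the digits of $\tpi$ itself, whose generating function has poles. We also leave Theorem \ref{A}(i) open for $q<q_0$. The size of $q$ is used only in Lemma \ref{L:long}.
\end{Remark}

\subsection{Outline of the paper}
Section \ref{S:tori} contains two rigidity statements on tori. Their proofs adapt arguments of Furstenberg \cite{Fur} (compare \cite{GS} for real matrix semigroups), of Einsiedler and Fish \cite{EF}, and of Host \cite{Host}.

In Section \ref{S:motives} we determine the algebra of Cartier operators of a $t$-motive. The use of these operators on $t$-motives goes back to Anderson \cite{And}, and the minimal subspace that we work with is modelled on the Cartier modules of Blickle and B\"ockle \cite{BB}.

In Section \ref{S:bases} we show that, for almost every prime $b$, the operators attached to $b$ generate a $b$-adically large semigroup. This gives Theorem \ref{B}. The same section contains the proof of Theorem \ref{C}.

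Section \ref{S:normal} proves Theorem \ref{A}. The main difficulty there is to show that the digits spend almost no time in long periodic stretches.

\section{Invariant sets and measures on tori}\label{S:tori}

We normalize $|\theta|=q$ and write $\|\cdot\|$ for the induced norm on $\TT^n$. The kernel of $a\in A$ on $\TT^n$ is $\TT^n[a]$, and the \emph{order} of a torsion point is the monic generator of its annihilator. Distinct torsion points of orders $a$ and $a'$ have distance at least $|aa'|^{-1}$. For a prime $b$, the completions of $A$ and $K$ at $b$ are $A_b$ and $K_b$. The product of the primes dividing $a$ is $\rad a$.

\subsection{Closed invariant sets}

\begin{Lemma}\label{L:shift}
Let $b$ be non-constant and let $Y\subseteq\TT^n$ be closed with $bY\subseteq Y$.
\begin{enumerate}[(a)]
\item If $aY=\TT^n$ for some $a\neq0$, then $Y=\TT^n$.
\item If $Y$ is infinite and $\ell\geq1$, then $Y-Y$ contains a point killed by $b^\ell$ but not by $b^{\ell-1}$.
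\end{enumerate}
\end{Lemma}

\begin{proof}
(a) Finitely many translates of $Y$ cover $\TT^n$, so $Y$ contains a ball. A power of $b$ maps this ball onto $\TT^n$.

(b) Otherwise $b$ is injective on $Y'=b^{\ell-1}Y$. By compactness there is $m$ such that each digit of a point of $Y'$ is determined by the next $m$ digits. The number of words of a given length occurring in $Y'$ is then bounded. So $Y'$ is finite, and so is $Y$.
\end{proof}

\begin{Definition}
Let $b$ be a prime and $n\geq2$. A finitely generated monoid $\Gamma\subseteq\Mat_n(A)$ is \emph{$b$-large} if it lies in $\GL_n(A_b)$ and its closure contains an open subgroup of $\SL_n(A_b)$.
\end{Definition}

\begin{Proposition}\label{P:sets}
Let $\Gamma$ be $b$-large. If a closed set $Y\subseteq\TT^n$ is stable under $b$ and $\Gamma$ and contains a non-torsion point, then $Y=\TT^n$.
\end{Proposition}

\begin{proof}
Let $a\in A$ be prime to $b$ and to all determinants in $\Gamma$, and put $\Gamma(a)=\{\gamma\in\Gamma\mid\gamma\equiv1\bmod a\}$. The closure of $\Gamma$ in $\GL_n(A_b)\times\GL_n(A/a)$ is a compact group. Hence the closure of $\Gamma(a)$ also contains an open subgroup of $\SL_n(A_b)$. There is therefore $e$ such that the $\Gamma(a)$-orbit of a point of order $b^\ell$, $\ell>e$, contains a coset of $\TT^n[b^{\ell-e}]$. This proves:
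\begin{itemize}
\item[$(*)$] a closed $\Gamma(a)$-stable set containing $b$-power torsion points of unbounded order is $\TT^n$.
\end{itemize}
Let $Y_0$ be the closure of the set of limit points of the sequences $(b^my)_m$, where $y\in Y$ is not torsion. It is a non-empty subset of $Y$, stable under $b$ and $\Gamma$.

Suppose first that $Y_0$ contains a point killed by some $c\neq0$. Then non-torsion points of $cY$ have arbitrarily long runs of zero digits, at arbitrarily late positions. Such points have infinitely many non-zero digits. Shift the last non-zero digit before a run to position $\ell$, and let the length of the run tend to infinity. This gives a point of $cY$ of order $b^\ell$. By $(*)$ and Lemma \ref{L:shift}(a), $Y=\TT^n$.

Suppose now that $Y_0$ has no torsion point. Take $a$ as above, choose $f\geq1$ with $b^f\equiv1\bmod a$, and enumerate $\TT^n[a]=\{\rho_1,\dots,\rho_m\}$. The sets $Y_i=Y_{i-1}\cap(Y_{i-1}-\rho_i)$ are closed and stable under $b^f$ and $\Gamma(a)$. If $Y_{i-1}$ is non-empty, it is infinite, since it has no torsion point. Then $Y_{i-1}-Y_{i-1}=\TT^n$ by Lemma \ref{L:shift}(b) and $(*)$, so $Y_i$ is non-empty. Thus $Y_0$ contains a coset of $\TT^n[a]$. As $\deg a$ is arbitrarily large, $Y_0=\TT^n$, a contradiction.
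\end{proof}

\subsection{Invariant measures}

\begin{Proposition}\label{P:measures}
Let $b$ be a prime and $\cG\subseteq A\setminus\{0\}$. Assume that the closure of $\cG$ in $A_b$ contains $1+b^eA_b$ for some $e\geq1$. Assume also that, for some $c>0$ and all large $\ell$, at least $q^{c\ell}$ elements of $\cG$ have degree at most $\ell$. Let $\mu$ be a probability measure on $\TT$ which is invariant under $b$ and $\cG$ and gives no mass to torsion points. Then $\mu$ is the Haar measure.
\end{Proposition}

\begin{proof}
Let $B_m(\xi)$ be the ball of radius $q^{-m}$ about $\xi$. Suppose that $\mu(B_m(\xi))=q^{-o(m)}$. We have $\mu(gB)\geq\mu(B)$ for $g\in\cG$ and every ball $B$. So for every large $\ell$, two of the sets $gB_{10\ell}(\xi)$ with $\deg g\leq\ell$ meet. Hence $\xi$ is within $q^{-9\ell}$ of a torsion point $\rho_\ell$ whose order has degree at most $\ell$. By the separation of torsion points $\rho_\ell=\rho_{\ell+1}$, so $\xi$ is torsion.

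By the Shannon--McMillan--Breiman theorem, almost every $b$-ergodic component of $\mu$ therefore has positive entropy. Let $\varphi_\ell(\xi)$ be the conditional probability of the first $\ell$ digits of $\xi$ given all the later ones. Since $\varphi_\ell(\xi)=\prod_{i<\ell}\varphi_1(b^i\xi)$, the ergodic theorem gives $\varphi_\ell\to0$ almost everywhere.

Let $\chi$ be the character of $\TT$ corresponding to $h\in A\setminus\{0\}$. Choose representatives in $\cG$ for the $|b|^{\ell-e}$ classes of $1+b^eA$ modulo $b^\ell$, and let $f(\xi)$ be the average of $\chi(g\xi)$ over them. The character $\eta\mapsto\chi((g-g')\eta)$ is trivial on $\TT[b^\ell]$ only if $b^\ell\mid h(g-g')$. Hence $\sum_{\eta\in\TT[b^\ell]}|f(\xi+\eta)|^2\leq|hb^e|$. We disintegrate $\mu$ over the cosets of $\TT[b^\ell]$ and apply the Cauchy--Schwarz inequality:
\[
\Bigl|\int\chi\,d\mu\Bigr|^2=\Bigl|\int f\,d\mu\Bigr|^2\leq|hb^e|\int\varphi_\ell\,d\mu\longrightarrow0.\qedhere
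\]
\end{proof}

\section{Anderson $t$-motives and Cartier operators}\label{S:motives}

\subsection{Basic notation}
An effective $t$-motive $\mot$ over $K$ of rank $r$ and dimension $\delta$ is given by a matrix $\Theta\in\Mat_r(K[t])$ with $\det\Theta\in K^\times(t-\theta)^\delta$. A rigid analytic trivialization is a matrix $\Upsilon\in\GL_r(\mathbb{C}_\infty\langle t\rangle)$ with $\Upsilon=\Upsilon^{(1)}\Theta$. The twist $f^{(e)}$ raises the coefficients of a series in $t$ to the power $q^e$.

\begin{Definition}\label{D:period}
A \emph{period of $\mot$ in $K_\infty$} is an element $x=\upsilon^{(1)}|_{t=\theta}\cdot h$, where $h\in K^r$ is a column and $\upsilon\in K_\infty\langle t\rangle^r$ is a row with $\upsilon=\upsilon^{(1)}\Theta$.
\end{Definition}

If $\Upsilon$ exists, then $\upsilon$ is an $\Fq[t]$-linear combination of its rows.

\begin{Hypothesis}\label{H}
The entries of $\Upsilon$ are linearly independent over $\oK(t)$, and $p\nmid\delta$.
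\end{Hypothesis}

The Zariski closure of $\Upsilon$ over $\oK(t)$ is a torsor under the motivic Galois group \cite[\S4]{Pap}. So the first condition says that this group spans $\Mat_r$, that is, acts absolutely irreducibly.

Since we always set $t=\theta$ in the end, \emph{we now rename the variables $(t,\theta)$ as $(\theta,z)$}. Then $\upsilon\in A\ls{1/z}^r$ and $f^{(e)}(z)=f(z^{q^e})$. After dividing $\upsilon$ by an element of $\Fq[z]$, we may assume that $\Theta\in\Mat_r(A[z])$. Let $\beta$ be its degree in $z$. We have
\[
\upsilon=\upsilon^{(e)}\Theta_e,\qquad\Theta_e:=\Theta^{(e-1)}\cdots\Theta^{(1)}\Theta,\qquad x=\upsilon(\theta^q)h.
\]
The first equation shows that the coefficient of $z^{-j}$ in $\upsilon$ has degree $O(\log j)$. This justifies all evaluations at $z=\theta^{q^s}$ below. For $a\in A$ we write $a(z)\in\Fq[z]$ for the same polynomial in $z$, so that $a(\theta^{q^s})=a^{q^s}$.

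The \emph{Cartier operator} on $K\ls{1/z}$ is the $K$-linear map
\[
\cC\Bigl(\sum f_jz^j\Bigr)=\sum f_{qj+q-1}z^j.
\]
It preserves the coefficient $\Res f$ of $z^{-1}$ and satisfies
\begin{equation}\label{E:cartier}
\cC^k(f^{(k)}g)=f\,\cC^k(g),\qquad f=\sum_{0\leq m<q^k}z^{q^k-1-m}\,\cC^k(z^mf)^{(k)}.
\end{equation}
We call the operators $\cC^k\circ z^m$ with $0\leq m<q^k$ the \emph{words of length $k$}. They are the products of $k$ words of length one.

\subsection{The algebra of Cartier operators}
In this subsection we assume Hypothesis \ref{H} and $\upsilon\neq0$. The entries of $\upsilon$ form a basis of a $K(z)$-subspace $\cN\subseteq K\ls{1/z}$ which is stable under twisting. A prime denotes $\partial/\partial\theta$. A \emph{connection} is an additive map $\nabla$ with $\nabla(cf)=c\nabla f+c'f$ for all scalars $c$.

\begin{Lemma}\label{L:N}
Let $e\geq1$ and let $\sigma$ be the $e$-fold twist on $\cN$.
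\begin{enumerate}[(a)]
\item The only $\sigma$-stable subspaces of $\cN$ are $0$ and $\cN$. The only linear endomorphisms commuting with $\sigma$ are the scalars in $K$.
\item No connection on $\cN$ commutes with $\sigma$. Moreover $\cN\cap K(z)=0$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(a) We return briefly to the original variables. Let $\upsilon\mathcal P$ be a proper stable subspace, where $\mathcal P$ is a space of columns. The span of $\Upsilon\mathcal P$ over the fraction field of $\mathbb{C}_\infty\langle t\rangle$ is stable under the $e$-fold twist, so it is defined over $\FF_{q^e}(t)$. Thus $c\Upsilon\mathcal P=0$ for a non-zero row $c$ over $\FF_{q^e}(t)$, and $\mathcal P=0$ by Hypothesis \ref{H}. An endomorphism $\upsilon\mapsto\upsilon U$ commutes with $\sigma$ if and only if $\Theta_eU=U^{(e)}\Theta_e$. Then $\Upsilon U=C\Upsilon$ with $C$ over $\FF_{q^e}(t)$, and Hypothesis \ref{H} forces $U=C$ to be scalar.

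(b) If $\nabla\upsilon=\upsilon U$, then $\Theta_eU=U^{(e)}\Theta_e+\Theta_e'$. So $\eta=\tr U$ satisfies
\[
\eta(z)-\eta(z^{q^e})=\delta\sum_{0\leq i<e}\frac1{\theta-z^{q^i}}.
\]
As $p\nmid\delta$, the function $\eta$ has a pole $\alpha$ which is transcendental over $\Fq$. Choose one such that $\alpha^{1/q^e}$ is not a pole. At $\alpha^{1/q^e}$ the left side has a pole of order at least $q^e$. The right side has no such pole, which is a contradiction. Finally, if $\cN\cap K(z)\neq0$, then $\cN=K(z)$ by (a), and $\partial/\partial\theta$ is a connection commuting with $\sigma$.
\end{proof}

The $K$-span of the $z^l\upsilon_i$ with $0\leq l\leq\beta$ is stable under all words. Fix a minimal non-zero stable subspace $\cV$ of it, and put $N=\dim\cV$. Let $\cS_k\subseteq\End(\cV)$ be the span \emph{over $\Fq$} of the words of length $k$.

\begin{Lemma}\label{L:V}
For every $e\geq1$, the words of length $e$ generate the $K$-algebra $\End(\cV)$, and no connection on $\cV$ commutes with all of them.
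\end{Lemma}

\begin{proof}
We use the following observation twice. If $0\neq f\in\cN$, then $f$ is not a polynomial in $z$, so $\Res(z^mf)\neq0$ for some $m\geq0$. Hence $\cC^k(z^mf)\neq0$ for all $k$.

Let $\cV_1,\cV_2\subseteq\cV$ be non-zero and stable under the words of length $e$. By \eqref{E:cartier}, $K(z)\cV_i\subseteq K(z)\cV_i^{(e)}$, and equality follows by comparing dimensions. So $K(z)\cV_i=\cN$ by Lemma \ref{L:N}. Take $0\neq f\in K[z]\cV_1\cap K[z]\cV_2$ and $m$ as above. For large multiples $k$ of $e$ we get $0\neq\cC^k(z^mf)\in\cV_1\cap\cV_2$. There is thus a smallest such subspace $\cV_0$. Since $K\cS_1\cV_0$ is another one, we have $\cV_0\subseteq K\cS_1\cV_0\subseteq\dots\subseteq K\cS_e\cV_0\subseteq\cV_0$. Hence $\cV_0=\cV$.

Let $u$ be a linear map or a connection on $\cV$ commuting with the words of length $e$. Put $u(\sum z^lf_l)=\sum z^lu(f_l)$ for $f_l\in\cV$. This is well defined: if $\sum z^lf_l=0$, then for each $m$ and all large multiples $k$ of $e$,
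\[
\cC^k\Bigl(z^m\sum z^lu(f_l)\Bigr)=u\,\cC^k\Bigl(z^m\sum z^lf_l\Bigr)=0,
\]
and the observation applies. By localization, $u$ extends to a linear map or a connection on $\cN$. Denominators can be taken in $K[z^{q^e}]$, so the extension commutes with $\cC^e$. By \eqref{E:cartier}, it commutes with the $e$-fold twist. Lemma \ref{L:N} now shows that $u$ is a scalar, and Burnside's theorem completes the proof.
\end{proof}

We need to know that the finite sets $\cS_k$ are themselves large.

\begin{Proposition}\label{P:scalars}
There are integers $k_0,k_1,e\geq1$ and $\lambda\in K\setminus K^p$ such that:
\begin{enumerate}[(a)]
\item $K\cS_k=\End(\cV)$ for all $k\geq k_0$;
\item for each $i\geq0$ there is $c_i\in K^\times$ such that $\cS_{k_1+ei}$ contains the scalars $c_iP(\lambda)$, for all polynomials $P$ over $\Fq$ of degree at most $i$.
\end{enumerate}
\end{Proposition}

\begin{proof}
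We use Razmyslov's central polynomial \cite[\S1.4]{Row}. This is a multilinear non-commutative polynomial $\psi$ with integer coefficients, alternating in $N^2$ of its variables, whose values on $\Mat_N(K)$ are scalars and are not all zero. By Lemma \ref{L:V}, it has a non-zero value $c$ on a tuple of words. Let $k_1$ be their total length. Then $1\in K\cS_{k_1}$, so the spaces $K\cS_{jk_1}$ increase with $j$. By Lemma \ref{L:V} they reach $\End(\cV)$. Since $K\cS_1\cV=\cV$, this gives (a).

We claim that some $\cS_k$ contains two elements $X_0,X_1$ with non-zero traces such that $\lambda:=\tr X_1/\tr X_0\notin K^p$. Otherwise there are $\omega_k\in K$ with $(\tr X)'=\omega_k\tr X$ on $\cS_k$. Fix a basis of $\cV$. For $k\geq k_0$, $X\in\cS_k$ and $Y\in\cS_{k_0}$ we have
\[
\tr(X'Y)=\omega_{k+k_0}\tr(XY)-\tr(XY').
\]
So the map $X\mapsto X'$ on $\cS_k$ extends to a $K$-linear map $D_k$ on $\End(\cV)$, and $D_{2k}(XY)=D_k(X)Y+XD_k(Y)$. Taking $X=1$ and then $Y=1$, we see that $\omega=D_k(1)$ is a scalar and that $D_k-\omega$ is a derivation. This derivation is inner, so $X'=\omega X+XC-CX$ on $\cS_k$ for some matrix $C$. Hence $X'=XC-CX$ on $\cS_{pk}$. This says that the connection $\partial/\partial\theta+C$ commutes with $\cS_{pk}$, contrary to Lemma \ref{L:V}. The claim follows.

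The map $x\mapsto XxY$ on $\End(\cV)$ has trace $\tr X\tr Y$. As $\psi$ is alternating in $x_1,\dots,x_{N^2}$, we obtain
\[
\tr X\,\tr Y\cdot\psi(x_1,x_2,\dots)=\sum_{j=1}^{N^2}\psi(x_1,\dots,Xx_jY,\dots).
\]
Apply this $i$ times, with $X=X_0$ and $Y\in\{X_0,X_1\}$. We get (b) with $e=2k$ and $c_i=c(\tr X_0)^{2i}$.
\end{proof}

\section{Digits in prime bases}\label{S:bases}

\subsection{The semigroup of a typical base}
We keep Hypothesis \ref{H}, and put $H_D=\sum_{0\leq l<D}z^l\cV$. This space has dimension at least $D$, and contains the $A$-lattice $\sum_{l<D}z^l(\cV\cap A\ls{1/z})$. Both are stable under $\cC$. If $b$ has degree $d<D(q^k-1)$, they are also stable under $X:=\cC^k\circ b(z)$. For $\kappa\geq1$ put
\begin{equation}\label{E:Z}
W=\cC^\kappa H_D,\qquad Z_j=\cC^\kappa X^j|_W\quad(j\geq1).
\end{equation}
We regard the $Z_j$ as matrices over $A$, by means of the image lattice $W_A\subseteq W$.

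\begin{Proposition}\label{P:large}
For almost every prime $b$ there are $D,k,\kappa$ as above such that $H_3\subseteq W$ and finitely many of the $Z_j$ generate a $b$-large monoid.
\end{Proposition}

\begin{proof}
Take $e$ and $\lambda$ from Proposition \ref{P:scalars}. Put $m=2ep$, $J_0=(3qN)^4$ and $J=mJ_0$. Fix a large $\kappa$. From Step 2 on, implied constants may depend on $\kappa$.

\smallskip
\emph{Step 1: the degrees.} Let $3q^\kappa<D\leq3q^{\kappa+1}$. Then $H_3\subseteq W\subseteq H_{3q}$, so $n:=\dim W$ satisfies $3\leq n\leq3qN$. Hence $\cC^\kappa H_{D-1}=W$ for all but at most $3qN$ of these $D$. Consider the degrees $d$ with
\[
(D-1)q^k\leq d<D(q^k-1)
\]
for some $k$ and some non-exceptional $D$. They have lower density $1-O(q^{-\kappa})$. Since $\kappa$ is arbitrarily large, it suffices to treat all but $o(q^d/d)$ primes of each such degree. We fix $D$ and write $U=H_D$ and $U_0=H_{D-1}$. Note that $\dim U/U_0\leq N$.

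\smallskip
\emph{Step 2: perturbations of $X$.} For large $k_2$, the words of length $k_2$ which map $U$ into $\cV$ have no common kernel on $U$. This follows from the observation in the proof of Lemma \ref{L:V}. Compose them with words spanning $\End(\cV)$, with the scalars of Proposition \ref{P:scalars}(b), and with $z^l$ for $l<D-1$. We find a basis $E_1,\dots,E_\nu$ of $\Hom(U,U_0)$ and an integer $i=k/e-O(1)$ with the following property. Every sum $\sum P_l(\lambda)E_l$ with $\deg P_l\leq i$ is of the form $\cC^k\circ a(z)$, where $\deg a<(D-1)q^k$.

Let $b$ be a uniformly random monic polynomial of degree $d$, and let $\Sigma\subseteq K^p$ be the $\Fq$-span of the $\lambda^{pj}$ with $0\leq pj<i$. Then the law of $X$ is an average of the laws of
\[
X=X_0+\sum_l(s_l+\lambda\dot s_l)E_l,
\]
where $X_0$ is fixed and $(s,\dot s)$ is uniform in $\Sigma^{2\nu}$.

\smallskip
\emph{Step 3: good tuples.} Call a $J_0$-tuple of matrices \emph{good} if they are invertible, their images under $\Ad$ span the same space as $\Ad(\GL_n)$, and the first one, say $Z$, satisfies $\tr Z\tr Z^{-1}\notin K^p$. This is a non-empty Zariski open condition on the matrices and their derivatives with respect to $\lambda$. Divide $Z_1,\dots,Z_J$ into $m$ tuples. We claim that the probability that none is good is $O(d^{-2})$.

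We work over $\oK$, on the affine space $\mathbb A=X_0+\Hom(U,U_0)$. The differential of $X\mapsto(Z_1,\dots,Z_J)$ sends $\Xi$ to the tuple with entries $\sum_{l<j}\cC^\kappa X^{j-1-l}\Xi X^l|_W$. Suppose that
\begin{equation}\label{E:krylov}
W^J\longrightarrow U,\qquad(w_l)\longmapsto\sum_{0\leq l<J}X^lw_l
\end{equation}
is injective. Then $\Xi$ can be prescribed independently on the spaces $X^lW$. Since $\cC^\kappa U_0=W$, the differential is surjective.

If \eqref{E:krylov} is not injective, write a relation in Horner's form. The partial results span a subspace $L$ of dimension $l\leq J$ with $L\cap W\neq0$ and $XL\subseteq L+W$. The subspaces of dimension $l$ meeting $W$ form a variety of dimension at most $n+(l-1)\dim U$. Each imposes at least $l(\dim U-N-l-n)$ independent affine conditions on $X\in\mathbb A$. So these $X$ lie in a closed set of codimension at least $\dim U-J(N+J+n)-n$. This exceeds $m$ for large $\kappa$.

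The matrices $Z_j$ and $dZ_j/d\lambda$ are polynomials in $s+\lambda\dot s$ and $\dot s$. In these coordinates their Jacobian is block triangular, with the above differential twice on the diagonal. Thus the pairs $(s,\dot s)$ giving no good tuple lie in a closed subset of $\oK^{2\nu}$ of codimension at least $m$, defined by equations of bounded degree. Such a set has $O(|\Sigma|^{2\nu-m})$ points in $\Sigma^{2\nu}$. As $|\Sigma|^{m}\gg q^{2k}\gg d^2$, the claim follows.

\smallskip
\emph{Step 4: openness.} Let $\Gamma$ be generated by a good tuple, and let $b$ be prime. The entries of the generators have degree $O(k)=O(\log d)$. So for large $d$ their determinants are units at $b$, and so is the derivative of $\phi=\tr Z\tr Z^{-1}$.

There are $d^{O(1)}$ non-constant rational functions of height $O(\log d)$. Each takes a value in a proper subfield of $\FF_{q^d}$ at $O(q^{d/2}\log d)$ points. After discarding $d^{O(1)}q^{d/2}$ primes, we may therefore assume that the residue of $\phi$ generates $A/b$ over $\FF_p$. The closed subfield of $K_b$ generated by $\phi$ then contains the constant field of $K_b$ and a uniformizer, so it is $K_b$.

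The Zariski closure of $\Gamma$ in $\PGL_n$ is a group, and it is infinite because $\phi$ is not constant. Its Lie algebra is stable under $\Ad(\GL_n)$, so it contains the image of $\mathfrak{sl}_n$. Since $n\geq3$, the group $\PGL_n$ has no subgroup of codimension one. Hence $\Gamma$ is Zariski dense.

We now apply Pink's theorem \cite[Theorem 0.2]{Pink}. For $n\geq3$ it says the following. A compact Zariski dense subgroup of $\PGL_n(K_b)$ lies in the $E$-points of a model over some closed subfield $E$, and its closed commutator subgroup is open in the $E$-points of the simply connected cover of this model. The field $E$ contains all adjoint traces, hence $\phi$. So $E=K_b$, and $\Gamma$ is $b$-large.
\end{proof}

\subsection{Disjunctivity}

\begin{Theorem}\label{T:dense}
Assume Hypothesis \ref{H}. Every period $x\in K_\infty\setminus K$ of $\mot$ is disjunctive in base $b$ for almost every prime $b$.
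\end{Theorem}

\begin{proof}
Let $b,D,k,\kappa$ be as in Proposition \ref{P:large}. Let $F$ be a column whose entries form an $A$-basis of $\cV\cap A\ls{1/z}$. By \eqref{E:cartier}, $F=BF^{(1)}$ with $B\in\Mat_N(A[z])$ of degree at most $q-1$ in $z$. On rows $y$ put $My=\cC(yB)$, so that $(My)F=\cC(yF)$. As $K(z)\cV=\cN$, we have $x=RF(\theta^{q^s})$ for some $s$ and some row $R\in K^N$. By Lemma \ref{L:shift}(a), we may multiply $x$ by a polynomial and assume $R\in A^N$.

For $R\in A^N$ and $Q=q^s$, define a point of the compact group $\TT[\![z]\!]^N$ by
\[
y(R,s)=\frac{R}{\theta^Q-z}=\sum_{l\geq0}\frac{R}{\theta^{(l+1)Q}}\,z^l\pmod{A[\![z]\!]^N}.
\]
Multiplying it by $P(z)\in A[z]$ has the same effect as multiplying it by $P(\theta^Q)$. Moreover $\cC$ sends $1/(\theta^Q-z)$ to $1/(\theta^{qQ}-z)$. Therefore
\begin{equation}\label{E:y}
b(z)\,y(R,s)=y(b^QR,s),\qquad My(R,s)=y\bigl(RB(\theta^Q),s+1\bigr).
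\end{equation}
The second operation does not change the value $RF(\theta^Q)$.

Let $\widetilde Y$ be the set of limits of sequences $y(R_i,s_i)$ such that $s_i\to\infty$,
\[
R_iF(\theta^{q^{s_i}})\in\{b^nx\mid n\geq0\},\qquad\text{and}\qquad\limsup\frac{\deg R_i}{q^{s_i}}\leq1+\frac d{q^k-1}.
\]
This set is closed. By \eqref{E:y} it is stable under the scalar $b$, under $M$, and under $M^k\circ b(z)$. Since $1+d/(q^k-1)<D+1$, its elements are polynomials of degree less than $D$. In the identity
\[
RF(\theta^Q)\equiv\sum_{l\geq0}\frac{R}{\theta^{(l+1)Q}}\Res(z^lF)\pmod A,
\]
the sum of the terms with $l\geq D$ tends to zero along such sequences. So the map $y\mapsto\Res(yF)$ sends $\widetilde Y$ into the closure of $\{b^nx\}$. Iterating $M$ and passing to a limit point, we see that $x$ is in the image.

Let $Y$ be the image of $\widetilde Y$ in $W_A\otimes_A\TT$ under $y\mapsto\cC^\kappa(yF)$. It is closed and stable under $b$ and all $Z_j$. It contains a point of residue $x$, which is not torsion. By Proposition \ref{P:sets}, $Y=W_A\otimes_A\TT$. As $\Res$ is non-zero on $W$, the closure of $\{b^nx\}$ contains $\Res(Y)=\TT$.
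\end{proof}

\begin{Example}\label{E:Carlitz}
\emph{Tensor powers of the Carlitz module.} Put
\begin{equation}\label{E:F}
F(z)=z^{-1}\prod_{i\geq0}\bigl(1-\theta z^{-q^i}\bigr).
\end{equation}
Then $F=z^{q-2}(z-\theta)F^{(1)}$ and $F(\theta^q)=\theta^{-q}\varpi$. Taking $\upsilon=F^n$, we see that $\varpi^n$ is a period of a motive of rank one and dimension $n$. It is transcendental \cite{Wade}, so the theorem applies whenever $p\nmid n$.
\end{Example}

\begin{Example}\label{E:Drinfeld}
\emph{Drinfeld modules.} We use the variables $(t,\theta)$ here. Let $\varphi_t=\theta+a_1\tau+a_2\tau^2$ be a Drinfeld module of rank $2$ over $K$ without complex multiplication over $\oK$. Let $G_\omega$ be the Anderson generating function of a period $\omega$, and let $G_C$ be that of $\tpi$. The row $\upsilon=(G_\omega,G_\omega^{(1)})/G_C$ satisfies
\[
\upsilon=\upsilon^{(1)}\begin{pmatrix}a_1&t-\theta\\a_2&0\end{pmatrix},\qquad\upsilon^{(1)}|_{t=\theta}\cdot\begin{pmatrix}a_1\\a_2\end{pmatrix}=\frac{\omega}{\tpi}.
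\]
The rows belonging to a basis of the period lattice form a rigid analytic trivialization. Hypothesis \ref{H} holds because $\varphi$ has Galois group $\GL_2$ \cite[Theorem 3.5.4]{CP}. If $0\neq\omega\in\tpi K_\infty$, then $\upsilon$ has coefficients in $K_\infty$, and $\omega/\tpi$ is transcendental by \cite{CP}. So $\omega/\tpi$ is disjunctive in almost every prime base.
\end{Example}

\subsection{Bases with sparse expansions}
We now drop Hypothesis \ref{H}.

\begin{Theorem}\label{T:sparse}
For every period $x\in K_\infty$ of an effective $t$-motive over $K$, there is a non-constant $b\in A$ such that $\|b^nx\|\to0$ along a set of $n$ of density one.
\end{Theorem}

\begin{proof}
Write $x=\upsilon(\theta^q)h$ and put $D=\beta+3$. For $\deg b<q^k$ and $l<D$, the matrix $\cC^k(z^lb(z)\Theta_k)$ has bounded degree in $z$ and degree $O(k)$ in $\theta$. The vanishing of these matrices therefore amounts to $O(k)$ linear conditions on $b$ over $\Fq$. For large $k$, there is a non-zero solution $b$ divisible by $\theta$ and by the denominators of $h$. Let $d=\deg b$.

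Suppose that $n=n_0+Q(1+q^kn_1)$ with $Q=q^s\geq(\log n)^2$ and $1\leq n_0\leq Q/d$. This only asks for a fixed pattern among the $q$-adic digits of $n$ beyond the first $O(\log\log n)$, so it holds for a set of density one. We have $b^nx=G(\theta^Q)R$, where
\[
G=b(z)^{1+q^kn_1}\upsilon,\qquad R=b^{n_0}\Theta_{s-1}(\theta^q)h\in A^r.
\]
Here $\deg R\leq(\beta+2)Q$ for large $n$. For $l<D$ we have $\Res(z^lG)=\Res\bigl(b(z)^{n_1}\cC^k(z^lb(z)\upsilon)\bigr)=0$. For all $l$ we have $\deg\Res(z^lG)=O(\log(n+l))$. Hence $\|b^nx\|\leq q^{-Q+O(\log n)}$.
\end{proof}

\section{Normality of the reciprocal of the Carlitz period}\label{S:normal}

In this section $F$ is the series \eqref{E:F} and $x=F(\theta^q)=\theta^{-q}\varpi$. For $q=2$ we have $x=1/\tpi$. Multiplication by $\theta^q$ preserves the Haar measure, so it suffices to prove that $x$ is normal. We fix a prime $b\neq\theta$ of degree $d$ and an integer $\kappa$ with $q^\kappa\geq2d$. Implied constants may depend on $q$ and $b$.

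\subsection{A product formula}
For $a\in A$ put $\gamma(a)=\Res(a(z)F)$. This map is $\Fq$-linear. It sends $\theta^j$ to $(-\theta)^i$ if $j$ is a sum of $i$ distinct powers of $q$, and to $0$ otherwise. In particular $\gamma(a)\equiv a(0)\bmod\theta$. The polynomials
\[
g(m):=\gamma(b^m)
\]
are thus prime to $\theta$, and $\deg g(m)\leq\ell+\kappa$ for $m<q^\ell$. By \eqref{E:cartier},
\begin{equation}\label{E:mult}
g(n_0+q^sn_1)=g(n_0)g(n_1)\qquad\text{if }n_0<q^{s-\kappa}.
\end{equation}
So $g$ is quasimultiplicative in the sense of Kropf and Wagner \cite{KW}, and $\cG=\{g(m)\mid m\geq0\}$ is a monoid.

Let $Q=q^s$ and $n=n_0+Qn_1$ with $n_0<q^{s-\kappa}$. We have $x=R_sF(\theta^Q)$ with $R_s\in A$ of degree $Q-q$. Hence
\[
b^nx\equiv b^{n_0}R_s\sum_{l\geq0}\gamma(\theta^lb^{n_1})\,\theta^{-(l+1)Q}\pmod A.
\]
The terms with $l\geq1$ have degree at most $-Q/2+O(\log n)$. Comparing with the case $n_1=0$, we get
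\begin{equation}\label{E:approx}
\|b^nx-g(n_1)\,b^{n_0}x\|\leq q^{-Q/2+O(\log n)}.
\end{equation}

To prove normality, it suffices to show for each fixed $u\geq0$ that $b^nx$ equidistributes when $n$ is uniform in $[uq^T,(u+1)q^T)$ and $T\to\infty$. Let $\mu$ be a limit of these distributions. It is invariant under $b$.

Let $s\geq2\log_qT$ be minimal such that the $\kappa$ digits of $n$ just below position $s$ vanish. With probability tending to one, $s\leq3\log_qT$. We condition on $s$ and $n_0$, and put $S=T-s$. Then $n_0\leq2S^3$, and $n_1$ consists of $S$ independent uniform digits with $u$ on top. By \eqref{E:approx}, we may replace $b^nx$ by
\[
\xi=G\,b^{n_0}x,\qquad G=g(n_1).
\]
All probabilities below refer to this model, and all estimates are uniform in $n_0$.

\begin{Lemma}\label{L:TV}
For $m<q^\ell$ and $e\geq1$, the laws of $G$ and $g(m)^eG$ have total variation distance $O(eq^\ell S^{-1/2})$. In particular, $\mu$ is invariant under $\cG$.
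\end{Lemma}

\begin{proof}
We may assume $m\neq0$. Cut the $S$ digits into pieces of length $\ell+2\kappa$, and call a piece special if it represents $0$ or $q^\kappa m$. Condition on the set of special pieces, say of size $\nu$, and on all other digits. By \eqref{E:mult}, $G=G_0\,g(m)^j$, where $G_0$ is fixed and $j$ is binomial with parameters $\nu$ and $1/2$. Shifting $j$ by $e$ changes its law by $O(e(\nu+1)^{-1/2})$. Finally $\nu$ is itself binomial, so the mean of $(\nu+1)^{-1}$ is $O(\ell q^\ell/S)$.
\end{proof}

We will assume the following hypothesis.

\begin{Hypothesis}\label{H:b}
The closure of $\cG$ in $A_b$ contains $1+b^eA_b$ for some $e\geq1$. There is $c>0$ such that $g$ takes at least $q^{c\ell}$ values on $[0,q^\ell)$ for all large $\ell$.
\end{Hypothesis}

By Proposition \ref{P:measures}, it then remains to show that $\mu(\TT[P_0])=0$ for every non-zero $P_0\in A$. Fix $P_0$ and put $\Pi=\prod_{m<S^{0.01}}g(m)$. Let $E(R)$ be the set of points within $q^{-R}$ of a torsion point whose order has degree at most $R/10$ and divides $P_0\Pi^j$ for some $j$. For $R\geq10\deg P_0$, this set contains a neighbourhood of $\TT[P_0]$ which does not depend on $S$. We will show that mass in $E(R)$ for a fixed large $R$ propagates up to $R=S^{0.48}$, and that there is no mass at that scale.

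\subsection{Propagation to a large scale}

\begin{Lemma}\label{L:short}
Assume Hypothesis \ref{H:b}, and let $\varepsilon>0$. For all large $R_0$, and then for all large $S$, there are $R\in[S^{0.48},2S^{0.48}]$ and a divisor $D$ of a power of $\Pi$, of degree $O(R)$, such that
\[
\PP\bigl(\xi\in E(R_0)\bigr)\leq\PP\bigl(D\xi\in E(R)\bigr)+\varepsilon.
\]
\end{Lemma}

\begin{proof}
Let $R_0\leq R<S^{0.48}$ and $\ell=\lfloor\min(R/20,\,0.01\log_qS)\rfloor$. Choose a set $\mathcal F$ of at least $q^{c\ell/2}$ values $g(m)$ with $m<q^\ell$, all of the same degree. This degree is at most $2\ell$. Choose a monic $D_1$ maximizing $|D_1|^{c/8}\cdot\#\{g\in\mathcal F:D_1\mid g\}$, and let $\mathcal H$ be the set of quotients $g/D_1$ which lie in $A$. Then $\#\mathcal H\geq q^{c\ell/4}$, so the common degree $\ell'$ of its elements satisfies $\ell\ll\ell'\leq2\ell$. By maximality,
\begin{equation}\label{E:spread}
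\text{each $a\in A\setminus\{0\}$ divides at most a proportion $|a|^{-c/8}$ of }\mathcal H.
\end{equation}
Choose $e$ with $R/10\leq e\ell'\leq R/5$.

We claim that if $\eta\notin E(1.1R)$, then $h^e\eta\in E(R)$ for at most a proportion $q^{-c'\ell}$ of the $h\in\mathcal H$, where $c'>0$ depends only on $c$. For such an $h$, the point $\eta$ is within $q^{-1.1R}$ of a torsion point whose order $\Delta$ divides $\Delta_hh^e$, where $\Delta_h$ is an order allowed in $E(R)$. Since $\deg\Delta\leq0.3R$, this torsion point does not depend on $h$. Since $\eta\notin E(1.1R)$, we have $\deg\Delta>0.11R$. Hence $\deg\gcd(\Delta,h^e)>R/100$.

Put $\Delta_0=\prod_PP^{\lfloor40v_P(\Delta)/e\rfloor}$, which has degree at most $120\ell'$. Comparing exponents at each prime gives
\[
\deg\gcd(\Delta,h^e)\leq e\deg\gcd(\Delta_0,h)+e\ell'/40.
\]
So $h$ is divisible by a divisor of $\Delta_0$ of degree greater than $\ell'/40$. As $\Delta_0$ has $q^{o(\ell)}$ divisors, the claim follows from \eqref{E:spread}.

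Let $D$ be any fixed polynomial. Apply Lemma \ref{L:TV} to the multipliers $(D_1h)^e$, average over $h\in\mathcal H$, and use the claim. This gives
\[
\PP\bigl(D\xi\in E(R)\bigr)\leq\PP\bigl(D_1^eD\xi\in E(1.1R)\bigr)+q^{-c'\ell}+O(S^{-0.01}).
\]
Here $\deg D_1^e=O(R)$. We iterate, starting from $D=1$ and $R=R_0$. There are $O(\log S)$ steps, and the sum of the errors is less than $\varepsilon$ when $R_0$ and $S$ are large.
\end{proof}

\subsection{Rational approximations}
The next lemma is in the spirit of the Mason--Stothers theorem. Let $\partial^{(j)}$ be the hyperderivative on $K_\infty$, given by $\partial^{(j)}\theta^n=\binom nj\theta^{n-j}$.

\begin{Lemma}\label{L:abc}
Fix $v_0$ and let $L$ be a large integer. Suppose that $r\in K$ has denominator $\Delta$ with $v_\theta(\Delta)\leq v_0$, and that $|\varpi-r|\leq q^{-M}$ with $M\leq q^L$. Then
\[
M\leq\deg\Delta+2L\deg\rad\Delta+O(L^2).
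\]
\end{Lemma}

\begin{proof}
Choose $j\in(L,2L]$ with a single non-zero $p$-adic digit, and let $Q$ be the least power of $p$ exceeding $j$. Let $s$ be minimal with $q^s\geq Q$, and put
\[
r_1=r\prod_{1\leq i<s}\bigl(1-\theta^{1-q^i}\bigr)^{-1}.
\]
For large $L$, the function $r_1$ vanishes at $\theta=0$. Its denominator $\Delta_1$ divides $\Delta$ times a polynomial of degree $O(L)$. So it suffices to show that $M\leq\deg\Delta_1+j\deg\rad\Delta_1$.

Expand $\prod_{i\geq s}(1-\theta^{1-q^i})$, and let $w$ be the sum of the terms involving at most $L$ of the monomials $\theta^{1-q^i}$. The other terms have degree at most $-q^L$, so $|r_1-w|\leq q^{-M}$. The exponents in $w-1$ are congruent to $1,\dots,L$ modulo $Q$. By Lucas' theorem $\partial^{(j)}w=0$, and hence $|\partial^{(j)}r_1|\leq q^{-M}$. The denominator of $\partial^{(j)}r_1$ divides $\Delta_1(\rad\Delta_1)^j$, so we are done unless $\partial^{(j)}r_1=0$.

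In that case the order $e$ of each pole of $r_1$ satisfies $\binom{-e}{j}\equiv0\bmod p$. By the choice of $j$, the least residue of $-e$ modulo $Q$ is less than $j$. So the least $Q$-th power $\Delta_2$ divisible by $\Delta_1$ has degree at most $\deg\Delta_1+j\deg\rad\Delta_1$. The polynomial $\Delta_2(r_1-1)$ has constant term $-\Delta_2(0)\neq0$, whereas $\Delta_2(w-1)$ has no exponent divisible by $Q$. Their difference therefore has absolute value at least $1$. This gives $\deg\Delta_2\geq M$.
\end{proof}

\begin{Lemma}\label{L:long}
There is an absolute constant $q_0$ with the following property. Suppose that $q\geq q_0$, or that $\deg\rad G\leq S^{0.46}$ with probability tending to one. Then $\PP(D\xi\in E(R))\to0$ as $S\to\infty$, for $D$ and $R$ as in Lemma \ref{L:short}.
\end{Lemma}

\begin{proof}
Put $a_0=Db^{n_0}$ and $L=\lceil4\log_qS\rceil$. Suppose that $a_0Gx$ is within $q^{-R}$ of a torsion point whose order $\Delta'$ is allowed in $E(R)$, and put $a=\Delta'a_0G$. Then there is $r\in K$, with denominator $\Delta$ dividing $a$, such that
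\[
|x-r|\leq q^{-R}|a_0G|^{-1}\leq q^{-0.9R}|a|^{-1}.
\]
We have $\deg a=O(S^3)$ and $v_\theta(a)\leq v_\theta(P_0)$. So Lemma \ref{L:abc}, applied to $\theta^qr$, gives
\[
0.9R\leq\sum_{P\mid\Delta}\bigl(2L-v_P(a/\Delta)\bigr)\deg P+O(L^2).
\]
Call a prime $P$ \emph{tight} if $P\mid\Delta$, $v_P(a/\Delta)<2L$ and $P\nmid P_0\Pi b$. Since $\deg(P_0\Pi b)\leq S^{0.02}$, the tight primes have total degree at least $S^{0.47}$. They all divide $G$. This proves the lemma under the second assumption.

For large $q$ we use a counting argument. Removing a few factors of $G$ exposes a tight prime, and the prime can then be recognized from the result.

\smallskip
\emph{Blocks.} Read the $S$ digits from the lowest one upwards, and end a \emph{block} as soon as its last $\kappa$ digits are zero. We obtain blocks $\beta_1,\dots,\beta_\nu$ and a remainder, to which we attach $u$. By \eqref{E:mult}, $G$ is the product of the $g(\beta_i)$ and the value of $g$ at the remainder. The $\beta_i$ are the first terms of a sequence of independent blocks. In this sequence a block of length $l$ has probability $q^{-l}$, and the lengths have an exponential tail.

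Let $\bar\nu$ be $S$ divided by the mean length. Let $p_P$ be the probability that $P\mid g(\beta)$ for a single block $\beta$, put $\lambda_P=\bar\nu p_P$, and let $N_P$ be the number of $i\leq\nu$ with $P\mid g(\beta_i)$. Call a string of digits \emph{typical} if
\begin{itemize}
\item $\bar\nu/2\leq\nu\leq2\bar\nu$,
\item all blocks and the remainder have length $O(\log S)$, and
\item $N_P\geq\lambda_P/4$ whenever $\lambda_P\geq100\ln S$.
\end{itemize}
Since $\sum_Pp_P<\infty$, the last condition concerns $O(S)$ primes. By Chernoff's bound on the first $\lceil\bar\nu/2\rceil$ blocks, it fails for each of them with probability at most $S^{-6}$. So a string is typical with probability tending to one. Let $\mathcal B$ be the set of typical strings with $D\xi\in E(R)$. Each of them has at least $S^{0.46}$ tight primes which do not divide the value at the remainder.

\smallskip
\emph{Deletion.} For a string in $\mathcal B$ and such a prime $P$, put $j=\min(N_P,2L)$. Delete $j$ of the blocks whose value is divisible by $P$. This gives a shorter string $\sigma$ with value $G/H$, where $\deg H=O(\log^2S)$. By the definition of tightness, $v_P(G/H)<v_P(\Delta)$.

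Thus $a_0(G/H)x$ is within $q^{-R}$ of the torsion point $a_0(G/H)r$, whose order divides $\Delta'H$ and is divisible by $P$. That order has degree at most $R/5$, so the torsion point is determined by $\sigma$. Its order has $O(\log^2S)$ prime factors not dividing $P_0\Pi$. Hence each $\sigma$ arises from only $O(\log^2S)$ primes $P$.

\smallskip
\emph{Counting.} Give each deletion the weight $q^{-S}/\binom{N_P}j$. The total weight is at least $S^{0.46}\,\PP(\mathcal B)$. Now fix the resulting string $\sigma$, of length $S'$, together with $P$ and $j$. These data determine $N_P$. To recover the original string, one chooses the positions and the contents of $j$ blocks. So the corresponding deletions have total weight at most
\[
q^{-S'}\,\frac{(2\bar\nu p_P)^j}{j!\binom{N_P}j}\leq q^{-S'}\Bigl(\frac{6\lambda_P}{N_P}\Bigr)^j.
\]
If $\lambda_P\geq100\ln S$, the last factor is at most $24^{2L}$. Otherwise it is at most $(600\ln S/j)^j\leq(75\ln q)^{2L}$. Since $L=4\ln S/\ln q+O(1)$, both bounds are $O(S^{0.1})$ once $q$ exceeds an absolute constant $q_0$.

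The length $S'$ takes $O(\log^2S)$ values, and for each of them the sum of $q^{-S'}$ over all $\sigma$ is at most $1$. Hence $S^{0.46}\,\PP(\mathcal B)=O(S^{0.1}\log^5S)$, and $\PP(\mathcal B)\to0$.
\end{proof}

\subsection{Normality results}
Lemmas \ref{L:short} and \ref{L:long} show that $\mu$ gives no mass to torsion points. Together with Lemma \ref{L:TV} and Proposition \ref{P:measures}, this proves the following criterion.

\begin{Proposition}\label{P:criterion}
Assume Hypothesis \ref{H:b} and, for every $u$, one of the two assumptions of Lemma \ref{L:long}. Then $x$ and $\varpi$ are normal in base $b$.\qed
\end{Proposition}

\begin{Theorem}\label{T:normal}
If $q\geq q_0$, then $\varpi$ is normal in base $b$ for almost every prime $b$.
\end{Theorem}

\begin{proof}
Apply Proposition \ref{P:large} with $\cV=KF$, and let $\Gamma$ be the resulting $b$-large monoid. We check Hypothesis \ref{H:b}. We have $F\in W_A$ and $\Res F=1$. By \eqref{E:Z} and \eqref{E:cartier}, a product $w$ of $i$ generators has the form $\cC^l\circ b(z)^m$, where $m$ has $O(i)$ digits. So $\Res(wF)=g(m)$. The closure of $\Gamma F$ contains a $b$-adic neighbourhood of $F$, which gives the first condition.

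By a theorem of Okni\'nski and Salwa \cite{OS}, a finitely generated subsemigroup of $\GL_n(K)$ either generates a virtually nilpotent group or contains a free semigroup on two generators. The first case is impossible for $\Gamma$. So the number of products of at most $i$ generators grows exponentially. As $\Gamma$ spans $\End(W)$, an element $w$ is determined by the values $\Res(w_1ww_2F)$, with $w_1,w_2$ in a fixed finite subset of $\Gamma$. This gives the second condition.
\end{proof}

\subsection{An explicit base}

\begin{Theorem}\label{T:explicit}
For $q=2$, the series $1/\tpi$ is normal in base $b=\theta^3+\theta+1$.
\end{Theorem}

\begin{proof}
We have $\cC(z^jF)=\theta^{j\bmod2}z^{\lfloor j/2\rfloor}F$. On column coordinates for the basis $F,zF,z^2F$, the operators $M_0=\cC$ and $M_1=\cC\circ b(z)$ are therefore
\[
M_0=\begin{pmatrix}1&\theta&0\\0&0&1\\0&0&0\end{pmatrix},\qquad
M_1=\begin{pmatrix}\theta+1&\theta&0\\\theta&1&\theta+1\\0&1&\theta\end{pmatrix}.
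\]
One checks that $M_1^3=b$. If $m$ has binary digits $m_0,\dots,m_l$, then $g(m)=\Res(M_{m_l}\cdots M_{m_0}F)$. Put $c=\theta^2+\theta+1$. On the span of $F$ and $zF$, where $\Res=(1,\theta)$, the operators $Z_i=M_0M_1^i$ are
\[
Z_0=\begin{pmatrix}1&\theta\\0&0\end{pmatrix},\qquad
Z_1=\begin{pmatrix}c&0\\0&1\end{pmatrix},\qquad
Z_2=\begin{pmatrix}\theta^3+1&\theta^3\\\theta&\theta+1\end{pmatrix}.
\]
We verify the assumptions of Proposition \ref{P:criterion} in three claims.

\smallskip
\emph{Claim 1: the closure of $\cG$ contains $1+bA_b$.} The matrix $Z_2$ has eigenvectors $(1,1)$ and $(\theta^2,1)$, with eigenvalues $1$ and $b$. Hence $\cG$ contains
\[
\Res(Z_1^iZ_2^jF)=\frac{(c^i+\theta)+b^j(c^i\theta^2+\theta)}{\theta^2+1}\qquad(i,j\geq0).
\]
The units in the closure of $\cG$ form a compact group. If $c^i\not\equiv\theta\bmod b$, we may divide by the limit as $j\to\infty$. So this group contains $1+b^j\rho_i$ for all $j\geq1$, where $\rho_i=(c^i\theta^2+\theta)/(c^i+\theta)$. As $c$ generates $(A/b)^\times$, the $\rho_i$ take six distinct values in $A/b=\FF_8$. These span $\FF_8$ over $\FF_2$, and the claim follows.

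\smallskip
\emph{Claim 2: $g$ takes exponentially many values.} Modulo $b$, the matrix $Z_2$ has image spanned by $(1,1)$ and kernel spanned by $(\theta^2,1)$. This kernel contains none of $(1,0)$, $(1,1)$ and $(c,1)$. Let $w$ be a non-empty product of the letters $Z_2$ and $Z_1Z_2$. Modulo $b$, the vector $wF$ is a non-zero multiple of $(1,1)$ or of $(c,1)$, according to the letter applied last. Both letters are invertible over $K$, so the $2^i$ products of length $i$ give distinct vectors. Each vector $v$ is determined by $\Res v$ and $\Res Z_1v$. So $g$ takes at least $2^{i/2}$ values at integers with $O(i)$ digits.

\smallskip
\emph{Claim 3: $\deg\rad G\leq S^{0.46}$ with probability tending to one.} Cut the digits of $n_1$ after each zero. A piece consisting of $i$ ones and a zero acts by $b^{\lfloor i/3\rfloor}Z_{i\bmod3}$. The letters $Z_0,Z_1,Z_2$ thus occur independently, with probabilities $4/7$, $2/7$ and $1/7$. Since $Z_0v=\Res(v)F$, the polynomial $G$ is the product of a power of $b$, at most $S$ factors $\Res(wF)$, and one last factor. Here $w$ runs over the words in $Z_1,Z_2$ between consecutive letters $Z_0$. With probability tending to one, the last factor has degree $O(\log S)$.

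Let $p_w$ be the product of the probabilities of the letters of $w$. The word $w$ occurs with probability at most $\min(1,Sp_w)\leq(Sp_w)^{0.45}$, and $\deg\Res(wF)\leq3|w|+1$. So the expected total degree of the distinct factors is at most
\[
S^{0.45}\sum_{i\geq0}(3i+1)\bigl((2/7)^{0.45}+(1/7)^{0.45}\bigr)^i.
\]
As $(2/7)^{0.45}+(1/7)^{0.45}<0.99$, this is $O(S^{0.45})$. Markov's inequality proves the claim.
\end{proof}

\end{document}
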